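\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\tripod}{\mathbb P^1\setminus\{0,1,\infty\}}

\begin{document}

\title{Constructing common tame covers of hyperbolic curves from Drinfeld modules and the Cartier operator}
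\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any two affine hyperbolic curves over $\Fb_2$, of arbitrary genera, have a common finite \'etale cover which is tame over both. For every prime $p$, we show that an affine hyperbolic curve over $\Fb_p$ shares a tame cover with the thrice punctured line if and only if one of its tame covers carries a Tango form. It follows that any two projective hyperbolic curves over $\Fb_2$ have common covers with arbitrarily small relative ramification.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $k$ be an algebraically closed field and let $U$ be a smooth connected curve over $k$. Let $\overline U$ be its smooth compactification, of genus $g$, and call the points of $\partial U=\overline U\setminus U$ the \emph{cusps} of $U$. The curve is \emph{hyperbolic} if
\[\chi(U):=2g-2+\#\partial U>0.\]
A \emph{tame cover} of $U$ is a connected finite \'etale cover $W\to U$ such that the ramification indices of $\overline W\to\overline U$ are invertible in $k$. Two curves $U$ and $U'$ are \emph{commensurable} if there is a diagram of tame covers
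\[\xymatrix@R=0.6cm{& Z\ar[dl]\ar[dr] & \\ U && U'.}\]
This is an equivalence relation. In characteristic zero its classes are very small.

\begin{theorem}[Mochizuki \cite{Mo}]\label{thm:Mo}
In characteristic zero, a hyperbolic curve is commensurable with only finitely many curves of given genus and given number of cusps.
\end{theorem}

Over $\Fb_p$ there is no uniformization theorem to separate the classes, and \'etale covers are expected to be far more flexible.

\begin{conjecture}[Bogomolov--Tschinkel \cite{BT}]\label{conj:BT}
Let $X$ and $Y$ be projective hyperbolic curves over $\Fb_p$. Then some finite \'etale cover of $X$ dominates $Y$.
\end{conjecture}

Bogomolov and Tschinkel proved this for hyperelliptic $X$. For recent progress over number fields, see \cite{Univ}. In these results the map to $Y$ is allowed to ramify. If one asks that both maps be unramified, one arrives at the common cover problem. We refer to \cite{Kr} for a study of \'etale correspondences in characteristic $p$.

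\begin{question}\label{q:main}
Are any two hyperbolic curves over $\Fb_p$, both projective or both affine, commensurable?
\end{question}

In the affine case tameness is the essential requirement. Wild covers do not even preserve hyperbolicity: by Abhyankar's trick every curve has an open subset which is finite \'etale over $\mathbb A^1$, see \cite{Ab,Ke}. The closest result for tame covers that we know in the literature is the tame Belyi theorem, due to Sa\"idi \cite{Sa} for odd $p$, and to Sugiyama--Yasuda \cite{SY} and Anbar--Tutdere \cite{AT} for $p=2$. It says that every curve over $\Fb_p$ has \emph{some} open subset which is a tame cover of $\tripod$. It gives no control of the points to be removed.

Here we answer the affine case of Question \ref{q:main} in characteristic two.

\begin{theorem}\label{thm:main}
Any two affine hyperbolic curves over $\Fb_2$ are commensurable. In particular, their tame fundamental groups have isomorphic open subgroups.
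\end{theorem}

So the analogue of Theorem \ref{thm:Mo} fails as badly as it can. We deduce Theorem \ref{thm:main} from a criterion valid for every $p$. Following \cite{Tan}, call a nonzero exact rational form $dh$ a \emph{Tango form} on $U$ if its order at every point of $U$ is divisible by $p$. Nothing is required at the cusps.

\begin{theorem}\label{thm:criterion}
An affine hyperbolic curve over $\Fb_p$ is commensurable with $\tripod$ if and only if one of its tame covers carries a Tango form.
\end{theorem}

\begin{corollary}\label{cor:allp}
Let $p$ be any prime, and let $\mathcal C$ be the commensurability class of $\tripod$ over $\Fb_p$.
\begin{enumerate}
\item If $U\in\mathcal C$, then every nonempty open subset of $U$ lies in $\mathcal C$.
\item All sufficiently small nonempty open subsets of any given curve lie in $\mathcal C$.
\item All affine hyperbolic curves of genus at most one lie in $\mathcal C$.
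\end{enumerate}
\end{corollary}

The Ehrenpreis conjecture, proved by Kahn--Markovic \cite{KM}, says that any two compact hyperbolic surfaces have finite covers which are nearly isometric. Theorem \ref{thm:main} gives an algebraic counterpart, which answers the projective case of Question \ref{q:main} up to an arbitrarily small error.

\begin{corollary}\label{cor:ehr}
Let $X$ and $Y$ be projective hyperbolic curves over $\Fb_2$.
\begin{enumerate}
\item For any $x\in X$ and $y\in Y$ there is a smooth connected projective curve $Z$ with tamely ramified finite maps to $X$ and $Y$, branched only over $x$ and $y$ respectively.
\item For any $\epsilon>0$ one can choose $Z$ so that both ramification divisors have degree less than $\epsilon\,(2g(Z)-2)$.
\end{enumerate}
\end{corollary}

We do not settle the projective case of Question \ref{q:main}, nor Conjecture \ref{conj:BT}. For odd $p$ and genus at least two, we do not know whether the condition in Theorem \ref{thm:criterion} always holds.

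\section{\bf Discussion and proof of Theorem \ref{thm:criterion}}

From now on $k=\Fb_p$. The ``only if'' part is clear, since $dx$ is a Tango form on every tame cover of $\tripod$.

For the converse, we use wild covers to produce tame ones. Two finite \'etale covers of $\mathbb A^1$ have a common \'etale cover, namely a component of their fiber product. Suppose that at all their cusps both covers define the same Galois local extension, up to tame base change. Then the wild ramification cancels in the fiber product. We shall arrange this with the local model $z^q+z^{-\lambda}$ at $z=\infty$. Starting from a Tango form, and passing to tame covers whenever needed, we
\begin{itemize}
\item obtain a function $t$ such that $t$ and $t-1$ are units, from torsion points of a Drinfeld module;
\item use $t$ and the periodicity of the Cartier operator over a finite field to kill $H^1$ of all line bundles of positive degree;
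\item integrate a Tango form to a function which is tamely ramified everywhere;
\item modify this function by roots of units, so that it agrees with the local model at every cusp.
\end{itemize}

Tame covers are stable under composition, components of fiber products and Galois closure. We take them inside a fixed separable closure of $k(U)$, so they form a directed system. A \emph{unit} of $U$ is an element of $\cO(U)^\times$. Adjoining an $N$-th root of a unit, with $p\nmid N$, gives a tame cover. An affine hyperbolic curve has tame covers with arbitrarily many cusps: use \'etale covers of $\overline U$ if $g\geq1$, and roots of a coordinate if $g=0$.

For a nonzero rational $1$-form $\omega$ and a point $x\in\overline U$, put
\[\ell_x(\omega)=\ord_x(\omega)+1.\]
Under pullback to a tame cover, $\ell_x$ is multiplied by the ramification index. If $dh\neq0$, then $\ell_x(dh)$ is the first exponent prime to $p$ in the expansion of $h$ in a local parameter. Hence
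\begin{equation}\label{eq:prim}
p\nmid\ell_x(dh),\qquad \ord_xh\leq\ell_x(dh),\qquad \ord_x\tau=\ell_x(dh)\ \text{ for some }\tau\in h+k(U)^p.
\end{equation}

\subsection{\bf Constructing units from torsion points of Jacobians and of Drinfeld modules.}

\begin{lemma}\label{lem:units}
Let $U$ be a curve with at least two cusps.
\begin{enumerate}
\item Let $\Sigma\subset\partial U$, and let $\varphi$ be a nonzero rational function with $\sum_{x\in\Sigma}\ord_x\varphi>0$. For every large $j$ there is a unit $v$, taking the value $1$ at all cusps outside $\Sigma$, such that $\varphi^{p^j}v$ vanishes at every point of $\Sigma$.
\item Let $x$ be a cusp. There are a tame cover unramified over $x$, an integer $a\geq0$, and a unit of the cover which has order $-p^a$ at every point over $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The groups $\mathrm{Pic}^0(\overline U)$ and $k^\times$ are torsion. So the divisors of the units with value $1$ on $\partial U\setminus\Sigma$ have finite index among the divisors of degree zero supported on $\Sigma$. Modulo such a subgroup, every divisor on $\Sigma$ of large enough degree is congruent to one with all coefficients positive. This gives (1). For (2), take a unit with a pole at $x$, of order $p^aM$ with $p\nmid M$, and adjoin its $M$-th root.
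\end{proof}

We recall the part of explicit class field theory that we need; see \cite{Ha} and \cite[Chapter 7]{Go}.

\begin{theorem}[Hayes]\label{thm:hayes}
Let $K$ be a global function field with constant field $\mathbb F_Q$, let $\infty$ be a place of degree one, and let $\mathcal A$ be the ring of functions regular away from $\infty$. There are a finite, everywhere unramified extension $H/K$ and a rank one Drinfeld $\mathcal A$-module over the integral closure $B$ of $\mathcal A$ in $H$ with the following property. For every nonzero ideal $\mathfrak a\subset\mathcal A$, the $\mathfrak a$-torsion points are the roots of a monic $\mathbb F_Q$-linear polynomial $\phi_{\mathfrak a}\in B[X]$ of degree $\#(\mathcal A/\mathfrak a)$, and the coefficient of $X$ in $\phi_{\mathfrak a}$ generates $\mathfrak aB$.
\end{theorem}

\begin{lemma}\label{lem:hayes}
Let $U$ be a curve with at least three cusps.
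\begin{enumerate}
\item Every divisor on $U$ becomes principal on some tame cover.
\item Some tame cover carries a function $t$ such that $t$ and $t-1$ are units and $t$ has a simple pole at some cusp.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a finite field $\mathbb F_Q$ over which $\overline U$, three cusps $a,b,\infty$ and the given divisor are defined, and apply Theorem \ref{thm:hayes}. Every ideal of $\mathcal A$ becomes principal in $B$, which gives (1).

Let $\mathfrak a,\mathfrak b$ be the ideals of $a,b$. Write $\phi_{\mathfrak a}=X^Q+c_aX$ and $\phi_{\mathfrak b}=X^Q+c_bX$, and choose nonzero roots $\xi_a,\xi_b$. These are $(Q-1)$-th roots of units, so $Hk(\xi_a,\xi_b)$ defines a tame cover $W$ of $U$. At a cusp over $a$, the function $\xi_a$ is a local parameter and $\xi_b$ has order zero. Thus $t=\xi_b/\xi_a$ has a simple pole there. The difference $\xi_b-\xi_a$ is a nonzero $\mathfrak{ab}$-torsion point, hence a root of the monic polynomial $\phi_{\mathfrak{ab}}(X)/X$. The constant term of this polynomial is a unit of $W$. So $\xi_b-\xi_a$ is a unit, and therefore $t-1$ is a unit.
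\end{proof}

\subsection{\bf Killing coherent cohomology on tame covers via periodicity of the Cartier operator.}

Let $V$ be a curve and let $A$ be a $\mathbb Q$-divisor on $\overline V$ whose coefficients on $V$ are integers. For a tame cover $\pi\colon W\to V$, put $\cO_W(A)=\cO_{\overline W}(\lfloor\pi^*A\rfloor)$. These sheaves are compatible with pullback of functions. For such a compatible system of Zariski sheaves $\cF_W$, we write
\[H^1_\infty(\cF)=\varinjlim_W H^1(\overline W,\cF_W),\]
and we say that a class \emph{dies} if it maps to zero in this limit.

\begin{proposition}\label{prop:vanishing}
If $V$ has at least three cusps and $\deg A>0$, then $H^1_\infty(\cO(A))=0$.
\end{proposition}

The proof twists the Cartier operator $C$ by $(p^d-1)$-th roots of units, as in the theory of generalized Hasse--Witt invariants \cite{Tam}. We use the following standard facts, see \cite{Se}. One has
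\[C(y^p\theta)=y\,C(\theta),\qquad \ell_x(C\theta)\geq\ell_x(\theta)/p,\qquad \mathrm{Res}_x(C\theta)^p=\mathrm{Res}_x\theta.\]
On holomorphic forms, $C$ is Serre dual to the Frobenius $F$ on $H^1(\cO)$. So a holomorphic form which is killed by no power of $C$ pairs nontrivially with some $F$-fixed class. An $F$-fixed class vanishes on an \'etale Artin--Schreier cover.

\begin{proof}
{\bf Step 1. Reduction.} We may replace $V$ by a tame cover, and $A$ by a linearly equivalent divisor. By Lemma \ref{lem:hayes}(1) we may assume that $A$ is supported on the cusps. Let $D$ be the sum of the cusps and put $\delta=\deg A/\deg D$. There are an integer $M>0$ and a unit $v$ with $\dv(v)=M(\delta D-A)$. Take $\alpha\in\mathbb Z_{(p)}$ close to $1/M$, adjoin $v^\alpha$, and add its divisor to $A$. We may thus assume that $A$ is supported on the cusps and has a positive coefficient at each of them. This persists on tame covers, so it suffices to show that every class in $H^1(\overline V,\cO_V(A))$ dies.

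Suppose not. By Serre duality there is a nonzero form
\[\omega\in H^0\big(\overline V,\Omega^1(-\lfloor A\rfloor)\big)\]
which is orthogonal to all classes that die. It is regular on $V$, and $\ell_x(\omega)$ exceeds the coefficient of $A$ at each cusp $x$. Hence $z\omega$ is holomorphic on $\overline W$, for every tame cover $W$ and every global section $z$ of $\cO_W(A)$.

{\bf Step 2. Every such form $z\omega$ is killed by a power of $C$.} Otherwise there is an $F$-fixed class $c\in H^1(\overline W,\cO)$ with $\langle c,z\omega\rangle\neq0$. Since $c$ dies, so does $zc\in H^1(\overline W,\cO_W(A))$. The class $\Tr(zc)\in H^1(\overline V,\cO_V(A))$ dies as well, because its pullback to a large Galois tame cover is a sum of conjugates of the pullback of $zc$. But
\[\langle\Tr(zc),\omega\rangle=\langle c,z\omega\rangle\neq0,\]
contrary to the choice of $\omega$.

{\bf Step 3. Creating a residue.} Take $t$ as in Lemma \ref{lem:hayes}(2), with a simple pole at the cusp $x$, and put $a=\ell_x(\omega)>0$. Then $\ell_x(t^a\omega)=0$. The numbers $p^j/N$ with $j\geq 0$ and $p\nmid N$ are dense in $\mathbb R_{>0}$. Choose one of them, $\beta=p^j/N$, and pass to the tame cover $W$ obtained by adjoining $t^{1/N}$. If $\beta$ is close enough to $a$, then $z_1=t^{a-\beta}$ is a section of $\cO_W(A/2)$. Put
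\[t_1=t^\beta,\qquad \omega_1=z_1\omega.\]
The functions $t_1$ and $t_1-1=(t^{1/N}-1)^{p^j}$ are units of $W$, since $t^{1/N}-1$ divides $t-1$. The form $\omega_1$ is holomorphic, and $t_1\omega_1=t^a\omega$ has a simple pole at some cusp.

{\bf Step 4. Periodicity.} Choose a finite field over which $W$, its cusps, $t_1$ and $\omega_1$ are defined. Among the forms defined over this field, let $\cH_0$ consist of those with poles bounded by $\partial W$. Let $\cH$ consist of those with poles bounded by the sum of $\partial W$ and the polar divisor of $t_1$. These are finite groups stable under $C$. So for all sufficiently divisible $d$, the operator $C^d$ on $\cH$ is one and the same idempotent $\Pi$. Its image $I$ lies in $\cH_0$. For $u\in\{t_1,t_1-1\}$ define
\[\Phi_u\colon\cH_0\to I,\qquad \Phi_u(\theta)=\Pi(u\theta).\]
By Step 2 we have $\Pi\omega_1=0$. Therefore
\[\eta:=\Phi_{t_1}(\omega_1)=\Phi_{t_1-1}(\omega_1).\]
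This form is nonzero, because $t_1\omega_1$ has a nonzero residue. On $I$ we have $\Phi_{t_1-1}=\Phi_{t_1}-\mathrm{id}$. Powers of $X$ and of $X-1$ are coprime in $\mathbb F_p[X]$, so $\eta$ cannot be killed by powers of both operators. Fix $u$ such that $\Phi_u^i(\omega_1)\neq0$ for all $i$.

Now adjoin $y=u^{-1/(p^d-1)}$, with $d$ as above and so large that $y$ is a section of $\cO(A/2)$. Since $y=y^{p^d}u$, we have $C^d(y\theta)=y\,\Phi_u(\theta)$ for $\theta\in\cH_0$. Hence
\[C^{di}(yz_1\omega)=y\,\Phi_u^i(\omega_1)\neq0\qquad\text{for all } i.\]
As $yz_1$ is a section of $\cO(A)$, this contradicts Step 2.
\end{proof}

\subsection{\bf Constructing tamely ramified primitives of Tango forms.}

An exact form has a tamely ramified primitive near each point, by \eqref{eq:prim}. We glue these local primitives, modulo higher and higher powers of Frobenius. Related gluing problems appear in \cite{SY} and \cite{Ho}. In our situation Proposition \ref{prop:vanishing} removes all the obstructions.

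\begin{proposition}\label{prop:primitive}
Let $V$ be a curve with at least $2p+2$ cusps, and let $P\in V$. Let $\omega$ be an exact form without zeros or poles on $V\setminus\{P\}$, such that
\[e:=\ell_P(\omega)>\chi(V)+1.\]
Then there are a tame cover $W\to V$ and $h\in\cO(W)$ with $dh=\omega$ and
\[\ord_xh=\ell_x(\omega)\quad(x\in\partial W),\qquad \ord_x\big(h-h(x)\big)=\ell_x(\omega)\quad(x\in W).\]
\end{proposition}

\begin{proof}
On every tame cover write $\ell_x=\ell_x(\omega)$. Thus $\ell_x=e$ at the points over $P$, and $\ell_x=1$ at the other points over $V$. The divisor $N=\sum_{x\in\partial V}\ell_x\cdot x$ has degree $\chi(V)+1-e<0$.

For $i\geq0$ we define two compatible systems of sheaves on the curves $\overline W$. The sheaf $\cF_i$ consists of the rational functions $\beta$ which are regular at the points of $W$ and satisfy
\[\ord_x\beta\geq\ell_x/p^i\quad(x\in\partial W),\qquad \ord_x\big(\beta-\beta(x)\big)\geq\ell_x/p^i\quad(x\in W).\]
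The sheaf $\cB_i$ consists of the exact rational forms $\alpha$ with $\ell_x(\alpha)\geq\ell_x/p^i$ at every point $x$. By \eqref{eq:prim} we have exact sequences
\begin{equation}\label{eq:seq}
0\longrightarrow\cF_{i+1}\xrightarrow{\ \beta\mapsto\beta^p\ }\cF_i\xrightarrow{\ d\ }\cB_i\longrightarrow0.
\end{equation}
The form $\omega$ is a global section of $\cB_0$. Any lift of it to a global section $h$ of $\cF_0$ has the required orders, again by \eqref{eq:prim}. So it suffices to show that $H^1_\infty(\cF_1)=0$.

If $p^i\geq e$, then $\cF_i=\cO(-N/p^i)$, and $H^1_\infty(\cF_i)=0$ by Proposition \ref{prop:vanishing}. By \eqref{eq:seq} and descending induction, it remains to show that $H^1_\infty(\cB_i)=0$ for $i\geq1$.

Write $\omega=dh_0$ with $h_0\in k(V)$. Then $h_0$ is a $p$-basis of each $k(W)$, so every exact form is uniquely a sum
\[\alpha=\sum_{l=1}^{p-1}\gamma_l^p\,h_0^{\,l-1}\omega,\qquad \gamma_l\in k(W).\]
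For $0\leq j\leq p-1$, let $\cB_i^j\subset\cB_i$ be defined by $\gamma_l=0$ for $l>j$. Given a point $x$, choose $\tau\in h_0+k(W)^p$ with $\ord_x\tau=\ell_x$. A form with $\gamma_l=0$ for $l>j$ can be rewritten as $\sum_{l\leq j}\gamma_{l,x}^p\tau^{l-1}\omega$, with $\gamma_{j,x}=\gamma_j$. The numbers $l\ell_x$ are distinct modulo $p$, so
\[\ell_x(\alpha)=\min_{l\leq j}\big(p\ord_x\gamma_{l,x}+l\ell_x\big).\]
For $j\geq1$, the map $\alpha\mapsto\gamma_j$ therefore identifies $\cB_i^j/\cB_i^{j-1}$ with the sheaf of functions $\gamma$ such that
\[\ord_x\gamma\geq-c\,\ell_x\ \text{ for all }x,\qquad\text{where } c=\frac{j-p^{-i}}{p}.\]
For $i\geq1$ we have $\frac1{2p}\leq c<1$. So this sheaf is $\cO(A)$ with $A=cN+\lfloor ce\rfloor P$. Since $\chi(V)\geq2p$, we get
\[\deg A>c\big(\chi(V)+1\big)-1>0.\]
Proposition \ref{prop:vanishing} applies to every graded piece, and hence $H^1_\infty(\cB_i)=0$.
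\end{proof}

We have no control of the values of $h$ at the points over $P$. All we shall use is that the nonzero ones are roots of unity. The next statement collects the data needed for the last step.

\begin{proposition}\label{prop:data}
Let $U$ be an affine hyperbolic curve with a Tango form. There are a tame cover $U_1$, a function $h\in\cO(U_1)$ with $dh$ nowhere zero on $U_1$, a partition $\partial U_1=R\sqcup S$, a power $r$ of $p$, and units $u$ and $u_x$ $(x\in S)$ of $U_1$, with the following properties.
\begin{enumerate}
\item For $x\in R$, the function $h$ has a finite nonzero value $b_x$ at $x$, the order $\ord_x(h-b_x)$ is prime to $p$, and $u\,(h-b_x)^r$ has value $1$ at $x$.
\item For $x\in S$, the order $\ord_xh$ is prime to $p$.
\item For $x\in S$, the function $uh^r$ vanishes at $x$.
\item For $x\in S$, the function $u_xh^r$ has value $1$ at $x$, and $u_x/u$ vanishes at every other cusp.
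\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $U$ has at least $2p+3$ cusps. The divisor of the Tango form $\omega$ on $U$ is $pE$ for some $E$. By Lemma \ref{lem:hayes}(1) we may assume that $E$ is principal. Dividing by a $p$-th power, we may assume that $\omega$ is exact and has no zeros or poles on $U$. By Lemma \ref{lem:units}(2) we may also assume that there are a cusp $P$ and a unit $u_0$ with $\ord_Pu_0=-r$, where $r$ is a power of $p$.

Put $V=U\cup\{P\}$. After multiplying $\omega$ by a high power of $u_0^{-p}$, we have $e=\ell_P(\omega)>\chi(V)+1$. Let $W$ and $h$ be given by Proposition \ref{prop:primitive}, and let $U_1\subset W$ be the inverse image of $U$. Let $R$ be the set of points over $P$ at which $h$ is nonzero, and let $S$ be the set of remaining cusps of $U_1$. Then (2) holds.

Let $\varpi$ be a local parameter of $V$ at $P$. At each $x\in R$ we have $h-b_x=c\,\varpi^e+\cdots$, and $c$ does not depend on $x$, because $dh=\omega$ comes from $V$. So (1) holds for a constant multiple $u$ of $u_0^e$.

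Properties (1) and (2) persist on tame covers, with $R$ and $S$ replaced by their inverse images. Apply Lemma \ref{lem:units}(2) to every point of $S$, and replace $U_1$ by a cover dominating all the resulting covers. Then for each $x\in S$ there is a unit $u'_x$ such that $-\ord_xu'_x/\ord_xh$ is a power of $p$.

Since $u$ is a unit, (1) and (2) give
\[\sum_{x\in S}\ord_x(uh^r)=r\sum_{x\in R}\ell_x(dh)+r\sum_{x\in S}\ell_x(dh)=r\,\chi(U_1)>0.\]
Apply Lemma \ref{lem:units}(1) with $\Sigma=S$ and $\varphi=uh^r$, and replace $(r,u)$ by $(p^jr,u^{p^j}v)$. This keeps (1) and achieves (3).

Replacing $(r,u)$ by $(pr,u^p)$ preserves (1)--(3). So we may assume that for each $x\in S$, a constant multiple $u_x$ of a power of $u'_x$ makes $u_xh^r$ equal to $1$ at $x$. By (3), the unit $u_x/u$ has a pole at $x$, so its orders at the other cusps have positive sum. Apply Lemma \ref{lem:units}(1) with $\Sigma=\partial U_1\setminus\{x\}$ and $\varphi=u_x/u$, using the same $j$ for all $x\in S$. We obtain units $v_x$. Replacing $(r,u,u_x)$ by $(p^jr,u^{p^j},u_x^{p^j}v_x)$ achieves (4).
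\end{proof}

\subsection{\bf Constructing \'etale covers of the affine line with a single type of wild ramification.}

Let $\lambda$ be a positive integer prime to $p$, and let $q\geq\lambda+2$ be a power of $p$. Put
\[n=q+\lambda,\qquad m=\frac{n}{q-1}.\]
Then $m\in\mathbb Z_{(p)}^\times$, $1<m\leq2$ and $qm=n+m$. Let $K_\infty=k((1/T))$, and let $K_\infty^t$ be its maximal tame extension. Define
\begin{equation}\label{eq:model}
M_{q,\lambda}=K_\infty^t(Y),\qquad Y^q+mY=T^m,
\end{equation}
where the coefficient $m$ is read in $\mathbb F_p$. The value group of $K_\infty^t$ is $\mathbb Z_{(p)}$ and $Y$ has valuation $-m/q$, so $[M_{q,\lambda}:K_\infty^t]=q$. The roots of \eqref{eq:model} differ by constants, and the conjugates of $T^m$ over $K_\infty$ differ by factors in $\mathbb F_q^\times$. Hence \emph{$M_{q,\lambda}$ is Galois over $K_\infty$}.

Let $\mathbb K=\bigcup_{p\nmid N}k((\varpi^{1/N}))$, with valuation normalized by $v(\varpi)=1$.

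\begin{lemma}\label{lem:local}
Let $f,z\in\mathbb K$. Suppose that $\nu=-v(z)$ is a positive element of $\mathbb Z_{(p)}^\times$, and that
\begin{equation}\label{eq:approx}
v\big(f-z^q-z^{-\lambda}\big)>(\lambda+2)\nu.
\end{equation}
Regard $\mathbb K$ as an extension of $K_\infty$ via $T\mapsto f$. Then $\mathbb K$ is isomorphic to $M_{q,\lambda}$ over $K_\infty$.
\end{lemma}

\begin{proof}
We have $v(f)=-q\nu$. The field $\mathbb K$ contains $K_\infty^t=\bigcup_{p\nmid N}k((f^{-1/N}))$. Choose $L=k((\varpi^{1/N}))$ containing $f$. Then $L$ has degree $q$ over $k((f^{-1/N\nu}))$, and $\mathbb K=LK_\infty^t$. So $[\mathbb K:K_\infty^t]\leq q$, and it suffices to solve \eqref{eq:model} in $\mathbb K$.

By \eqref{eq:approx} we can write $f=z^q(1+z^{-n}+\rho)$ with $v(\rho)>(n+2)\nu$. Also $v(z^{-2n})>(n+2)\nu$. With compatible choices of $(q-1)$-th roots, the binomial series gives
\[f^m=z^{qm}+mz^{m}+\varepsilon,\qquad v(\varepsilon)>(n+2)\nu-qm\nu=(2-m)\nu\geq0.\]
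By Hensel's lemma $\varepsilon=Y_0^q+mY_0$ for some $Y_0\in\mathbb K$. Then $Y=z^m+Y_0$ solves \eqref{eq:model}.
\end{proof}

Say that a finite \'etale map $f\colon W\to\mathbb A^1$ is \emph{of type $(q,\lambda)$} if, at every cusp of $W$, the maximal tame extension of the completed local field is isomorphic to $M_{q,\lambda}$ over $K_\infty$. As in Abhyankar's trick, we make an \'etale function finite by adding a $p$-th power. The work lies in choosing that $p$-th power.

\begin{proposition}\label{prop:type}
Let $U$ be an affine hyperbolic curve with a Tango form. There is a positive integer $\lambda_0$ prime to $p$ with the following property. For every positive multiple $\lambda$ of $\lambda_0$ prime to $p$, and every sufficiently large power $q$ of $p$, some tame cover of $U$ admits a finite \'etale map to $\mathbb A^1$ of type $(q,\lambda)$.
\end{proposition}

\begin{proof}
Take the data of Proposition \ref{prop:data}. For $x\in S$ put $\alpha_x=\ord_x(uh^r)/r>0$. Since $k=\Fb_p$, we can choose $\lambda_0$ prime to $p$ with
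\[b_x^{\lambda_0}=1\quad(x\in R),\qquad \lambda_0>2r\alpha_x\quad(x\in S).\]
Fix $\lambda$. All limits below are for $q\to\infty$. We assume that $q'=q/r$ is divisible by $p$. Let $U_2\to U_1$ be the tame cover obtained by adjoining the units
\[s=u^{1/n},\qquad w_x=(u_xs^{-q})^{1/\lambda}\quad(x\in S),\]
and put
\begin{equation}\label{eq:f}
f=s^{q'}h+\sum_{x\in S}w_x^{q'}.
\end{equation}
This function is regular on $U_2$, and $df=s^{q'}dh$ has no zero there. We shall verify the hypotheses of Lemma \ref{lem:local} at every cusp of $U_2$. In particular $f$ has a pole at every cusp, so $f\colon U_2\to\mathbb A^1$ is finite \'etale, and the proposition follows.

Fix a cusp of $U_2$, lying over $x\in\partial U_1$. Embed its local field in $\mathbb K$, with $\varpi$ a local parameter of $\overline U_1$ at $x$. Each of $s$ and the $w_{x'}$ is a monomial in $\varpi$ times an element of $1+\varpi k[[\varpi]]$. Its $q'$-th power is therefore a monomial times an element of $1+\varpi^{q'}k[[\varpi]]$. For $x'\in S$ different from $x$, property (4) gives
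\[v(w_{x'})=\frac1\lambda\Big(\ord_xu_{x'}-\frac qn\ord_xu\Big)\longrightarrow\frac1\lambda\ord_x(u_{x'}/u)>0.\]
Hence
\begin{equation}\label{eq:other}
v(w_{x'}^{q'})\longrightarrow\infty\qquad(x'\neq x).
\end{equation}

{\bf Case 1. $x\in R$.} Put $b=b_x$ and $e=\ord_x(h-b)$. Then $v(s)=-re/n$. Put $\nu=e/n\in\mathbb Z_{(p)}^\times$, so that
\[v(s^{q'}b)=-q\nu,\qquad v\big(s^{q'}(h-b)\big)=\lambda\nu.\]
Let $z\in\mathbb K$ be the monomial such that $z^q$ is the leading term of $s^{q'}b$. By (1) and the choice of $\lambda$, the element
\[\big(s^{q'}(h-b)\big)^q\big(s^{q'}b\big)^\lambda=\big(u\,(h-b)^r\big)^{q'}b^\lambda\]
has leading term $1$. Since $q$-th roots are unique, the leading term of $s^{q'}(h-b)$ is $z^{-\lambda}$. Thus
\[v(s^{q'}b-z^q)\geq q'-e,\qquad v\big(s^{q'}(h-b)-z^{-\lambda}\big)\geq1.\]
With \eqref{eq:other}, this gives $v(f-z^q-z^{-\lambda})\geq1$ for large $q$. As $(\lambda+2)\nu\to0$, we obtain \eqref{eq:approx}.

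{\bf Case 2. $x\in S$.} Put
\[a=v(s^{q'}h)=\ord_xh+\frac{q'}{n}\ord_xu.\]
By (2) and $p\mid q'$ we have $a\in\mathbb Z_{(p)}^\times$. Also $a\to\alpha_x$, so $0<2ra<\lambda$ for large $q$. Put $\nu=a/\lambda$. By (4), the element
\[(w_x^{q'})^\lambda(s^{q'}h)^q=(u_xh^r)^{q'}\]
has leading term $1$. So $v(w_x^{q'})=-q\nu$. Let $z\in\mathbb K$ be the monomial such that $z^q$ is the leading term of $w_x^{q'}$. Then the leading term of $s^{q'}h$ is $z^{-\lambda}$, and
\[v(w_x^{q'}-z^q)\geq q'-q\nu\geq q'/2,\qquad v(s^{q'}h-z^{-\lambda})\geq a+1.\]
With \eqref{eq:other}, this gives $v(f-z^q-z^{-\lambda})\geq a+1$ for large $q$. As $(\lambda+2)\nu=a+2a/\lambda<a+1$, we again obtain \eqref{eq:approx}.

The estimates depend only on $x\in\partial U_1$. So one lower bound on $q$ serves for all cusps of $U_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
It remains to prove the ``if'' part, and we may assume that $U$ itself carries a Tango form. So does $U'=\tripod$. Apply Proposition \ref{prop:type} to both curves, with the same $\lambda$ and the same $q$. We obtain tame covers $W\to U$ and $W'\to U'$ with finite \'etale maps to $\mathbb A^1$ of type $(q,\lambda)$. Let $Z$ be a connected component of $W\times_{\mathbb A^1}W'$:
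\[\xymatrix@R=0.6cm{
&& Z\ar[dl]\ar[dr] && \\
U & W\ar[l]\ar[dr] && W'\ar[dl]\ar[r] & U'\\
&& \mathbb A^1 &&
}\]
The curve $Z$ is finite \'etale over $W$ and over $W'$. Its completed local field at a cusp is a compositum $LL'$ in a separable closure of $K_\infty$, where $L$ and $L'$ are local fields of $W$ and $W'$. Since $M_{q,\lambda}$ is Galois over $K_\infty$, it has only one copy in this separable closure. This copy is the maximal tame extension of both $L$ and $L'$. Hence $LL'$ is tame over $L$ and over $L'$, and $Z$ is a common tame cover of $U$ and $U'$.
\end{proof}

\section{\bf Proof of Theorem \ref{thm:main} and of the corollaries}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p=2$, and let $h$ be any rational function on $U$ which is not a square. By \eqref{eq:prim}, every $\ell_x(dh)$ is odd. So $dh$ has even order everywhere, and it is a Tango form. By Theorem \ref{thm:criterion}, every affine hyperbolic curve is commensurable with $\tripod$. Hence any two of them are commensurable with each other.
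\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:allp}]
We apply Theorem \ref{thm:criterion}. Tame covers and Tango forms restrict to open subsets, which gives (1). A nonzero exact form is a Tango form away from its zeros and poles, which gives (2). For (3) there are two cases.

{\bf Case 1. $g=0$.} Take $dx$, where $x$ is a coordinate with its pole at a cusp.

{\bf Case 2. $g=1$.} Let $\eta$ be a nonzero holomorphic form on $\overline U$. It has no zeros. If $C\eta=0$, then $\eta$ is exact, and so it is a Tango form. Otherwise we rescale $\eta$ so that $C\eta=\eta$, and then $\eta=dh/h$ for some $h$. The residues of $\eta$ vanish, so $p$ divides $\dv(h)$. Hence $dh=h\eta$ is a Tango form.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ehr}]
We prove both parts at once. Choose connected finite \'etale covers $X'\to X$ and $Y'\to Y$ with $\chi(X'),\chi(Y')>1/\epsilon$, and points $x'$ over $x$ and $y'$ over $y$. By Theorem \ref{thm:main}, the curves $X'\setminus\{x'\}$ and $Y'\setminus\{y'\}$ have a common tame cover. Let $Z$ be its compactification. The maps from $Z$ to $X$ and $Y$ are tamely ramified, and they are branched only over $x$ and $y$.

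Let $d$ be the degree of $Z\to X'$. This map is tame and has at most one branch point. So its ramification divisor, which is also that of $Z\to X$, has degree less than $d$. By the Riemann--Hurwitz formula,
\[d\leq\frac{2g(Z)-2}{\chi(X')}<\epsilon\,(2g(Z)-2).\]
The same argument applies to $Y$.
\end{proof}

\begin{remark}
The ground field in Theorems \ref{thm:main} and \ref{thm:criterion} cannot be enlarged. Let $k'\supset k=\Fb_p$ be algebraically closed, and suppose that $\mathbb P^1\setminus\{0,1,\infty,\mu\}$ and $\tripod$ have a common tame cover $Z$ over $k'$. As a tame cover of $\tripod$, the curve $Z$ descends to $k$ together with its cusps. So every unit of $Z$ is a constant times a unit defined over $k$. Apply this to the coordinate of $\mathbb P^1\setminus\{0,1,\infty,\mu\}$. Evaluating at a cusp over $1$ shows that the constant lies in $k$. Evaluating at a cusp over $\mu$ then gives $\mu\in k$.
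\end{remark}

\end{document}
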